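# Exact fair division of a mixed manna in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bogomolnaia, Moulin, Sandomirskiy and Yanovskaya showed that the competitive divisions of goods and bads are the critical points of the Nash product. In particular, an efficient envy-free allocation in the weak core from equal split always exists. When bads dominate, no polynomial-time algorithm is known for finding an exact critical point.

We show that exact criticality is not needed for exact fairness. Near every approximate local maximum of the Nash product, at inverse-polynomial accuracy, there is an allocation that is exactly efficient, envy-free, group fair and in the core from equal split. This gives a polynomial-time algorithm for arbitrary additive utilities and any numbers of agents and items. As a special case, it solves the open problem of computing an envy-free Pareto optimal allocation of divisible chores.

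## 1. Model and known results

There are $n\ge2$ agents and $m$ divisible, non-disposable items, each in unit supply. Agent $i$ values a bundle $y\in\mathbb R^m_+$ at $u_i\cdot y$, where the $u_{ij}$ have arbitrary signs. An *allocation* is a tuple of bundles $z=(z_1,\dots,z_n)$ with $\sum_i z_i=\mathbf 1$. We write $\mathbf 1_S$ for the indicator vector of $S$ and $\mathbf 1_i$ for a unit vector.

Let $N_+$ be the set of agents who value some item positively. A problem is:

- *negative* if no allocation gives everyone nonnegative utility;
- *positive* if $N_+\ne\emptyset$ and some allocation gives positive utility to all of $N_+$ and zero to the others;
- *null* otherwise.

The main theorem of [1] describes the competitive divisions with equal budgets. In a positive problem they maximize the product of the utilities of $N_+$. In a null problem they give everyone zero. In a negative problem they are the efficient, strictly negative critical points of the product of disutilities. They always exist. By Lemma 1 of [1], they are efficient and envy-free, guarantee fair shares, and lie in the weak core from equal split. The theorem was extended to concave homogeneous utilities in [2].

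The positive and null cases are convex problems. For additive negative problems, the best results I know are the following.

- **Special cases.** Exact competitive divisions can be found in polynomial time when the number of agents, items or bads is fixed [3, 4, 5]. The same holds for bads with bivalued costs [6] or with a cost matrix of rank at most two [11].
- **General problems.** There is an exact pivoting algorithm with no known polynomial bound [7]. Approximate equilibria can be found in time polynomial in the input size and $1/\varepsilon$; see [8] and, for bads, [9, 10]. These do not guarantee exact envy-freeness together with exact efficiency.
- **Hardness.** With unequal budgets, computing an exact equilibrium for bads is CLS-complete [11, 12].

Garg, Murhekar and Qin [6] state that efficiently computing an envy-free Pareto optimal allocation of divisible chores is open, and they solve the bivalued case. To my knowledge the general case has remained open.

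## 2. New results

The following definition collects the usual fairness properties.

**Definition.** A *$Q$-objection* to an allocation $z$ consists of vectors $a,b\in\mathbb Z^n_{\ge0}$ with $1\le\sum a_i=\sum b_i\le Q$, and bundles $y_i$ for the agents with $a_i>0$, such that
$$\sum_i a_iy_i=\sum_k b_kz_k,\qquad u_i\cdot y_i\ge u_i\cdot z_i\quad\text{whenever } a_i>0,$$
with at least one strict inequality. The allocation is *$Q$-fair* if it has no $Q$-objection.

An $n^2$-fair allocation has all the following properties.

| Property | $a$ | $b$ |
|---|---|---|
| No envy | $\mathbf 1_i$ | $\mathbf 1_k$ |
| Pareto efficiency | $\mathbf 1$ | $\mathbf 1$ |
| Fair share | $n\mathbf 1_i$ | $\mathbf 1$ |
| Core from equal split | $n\mathbf 1_S$ | $\lvert S\rvert\mathbf 1$ |
| Group fairness (cf. [13, 14]) | $\lvert T\rvert\mathbf 1_S$ | $\lvert S\rvert\mathbf 1_T$ |

With $Q=(Rn)^2$, the same properties hold in the $R$-fold replica economy of Debreu and Scarf [15].

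**Theorem 1.** Given rational utilities and an integer $Q\ge n$, a deterministic algorithm, running in time polynomial in the input length and $Q$, finds the type of the problem and an allocation $z$ as follows.

1. In a positive or null problem, $z$ is competitive. It admits no objection, of any size, in which all members gain strictly.
2. In a negative problem, $z$ gives everyone negative utility and is **exactly $Q$-fair**. It is also competitive for individual budgets within $1/Q$ of $-1$.

Thus every property in Lemma 1 of [1], together with the sign conclusion of its main theorem, can be attained exactly in polynomial time in every problem.

Part 2 is the new statement. Part 1 follows from [1] by standard convex optimization. Its restriction to strict gains is necessary, as the example in Remark 1 of [1] shows.

The algorithm rests on a quantitative strengthening of the negative case of the theorem in [1]. Put
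$$d=-u,\qquad D_i(z)=d_i\cdot z_i,\qquad \mathcal U=\{D(z):z\text{ an allocation}\}+\mathbb R^n_+ .$$
The problem is negative exactly when $0\notin\mathcal U$. In that case, for $x\in\mathbb R^n_{++}$ define
$$t(x)=\min\{t\ge0:tx\in\mathcal U\}>0,\qquad \mathcal F=\{t(x)x:x\in\mathbb R^n_{++}\}.$$

Let $x^{ik\sigma}$ be obtained from $x$ by multiplying $x_i$ by $1+\sigma$ and dividing $x_k$ by $1+\sigma$. Call $D\in\mathcal F$ *$\sigma$-stable* if
$$t(D^{ik\sigma})\le1+\sigma^2\qquad\text{for all }i\ne k.$$
This says that none of these $n(n-1)$ moves along $\mathcal F$ raises the Nash product $\prod_iD_i$ by a factor above $(1+\sigma^2)^n$.

Throughout, fix
$$\lambda=\frac1{24n^3},\qquad \kappa=\frac{\lambda}{16n^2Q},\qquad s=\frac{\kappa}{6n},\qquad s'=\frac{s}{12n^2},\qquad \rho=\frac{s}{2n}.$$
These numbers do not depend on the utilities or on $m$.

**Theorem 2.** Consider a negative problem and an integer $Q\ge n$.

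1. If $D^0\in\mathcal F$ is both $s$-stable and $s'$-stable, there is a $Q$-fair allocation $z$ with $|D_i(z)/D^0_i-1|\le\rho$ for all $i$. It is competitive for budgets within $\kappa$ of $-1$. For rational data it can be computed from $D^0$ in polynomial time.
2. Conversely, if $z$ is $2Q$-fair and $D(z)\in\mathbb R^n_{++}$, then
$$\sum_i \frac{D_i(z')}{D_i(z)}\ge n-\frac{n^2}{Q}\qquad\text{for every allocation }z'.$$

Without the error term, the last inequality is the criticality condition of [1]. A maximizer of the Nash product on $\mathcal F$ is stable at every scale, so letting $Q\to\infty$ in part 1 recovers the existence statement of [1].

*An approximate equilibrium would not suffice in part 1.* Take two bads with $d_1=(1,H)$ and $d_2=(1,1+\varepsilon)$, where $0<\varepsilon\le1$ and $H$ is large. Giving bad $i$ to agent $i$ is competitive for budgets $-1$ and $-1-\varepsilon$, and has $D_1=1$. Every envy-free allocation has $D_2\le1+\varepsilon/2$, which forces $D_1\ge H\varepsilon/4$.

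The last result shows how far equal entitlements can be relaxed. Given positive integer entitlements $B_i$, write $B(S)=\sum_{i\in S}B_i$. Call $z$ *weighted group fair* if there are no nonempty groups $S,T$ such that $S$ can divide $\frac{B(S)}{B(T)}\sum_{k\in T}z_k$ with all its members weakly better off and one strictly.

**Theorem 3.** Suppose all $d_{ij}>0$. A weighted group fair allocation can be found in polynomial time if the entitlements are written in unary. If they are written in binary, the problem is CLS-hard, even when only groups of size at most two are considered.

The theorems concern additive utilities only. They do not decide whether an exact equal-budget equilibrium can be found in polynomial time. I have not optimized the polynomial in Theorem 1.

**Method.** The idea of increasing the Nash product along the frontier comes from [1, 8]. Flow decomposition and shortest-path potentials are standard tools. The new argument uses stability at two scales to make room for a small correction of the disutility profile. After the correction, any transfer that exploits an income difference loses slightly more in efficiency than it gains, apart from a tiny exceptional stock of items. Integrality of $a-b$ makes that stock harmless.

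## 3. Supporting weights

In Sections 3 and 4 the problem is negative. The function $t$ is nonincreasing, homogeneous of degree $-1$, and computable by linear programming.

For $\beta\in\mathbb R^n_+$ define
$$p_j=\min_i\beta_id_{ij},\qquad h(\beta)=\sum_jp_j=\min_{D\in\mathcal U}\beta\cdot D.$$
Here $p_j$ is a payment for taking item $j$; the price in the convention of [1] is $-p_j$.

A strictly positive $\beta$ *supports* $z$ if $z_{ij}>0$ implies $\beta_id_{ij}=p_j$. Agent $i$ then earns
$$E_i=p\cdot z_i=\beta_iD_i(z).$$
Every bundle $y$ satisfies $\beta_id_i\cdot y\ge p\cdot y$. So $z_i$ minimizes her disutility among bundles earning at least $E_i$, and no minimizer earns more. Hence $z$ is competitive for the budgets $-E_i$.

Each $D\in\mathcal F$ is a boundary point of the convex, upward closed set $\mathcal U$. It therefore has a *normal*: a vector $\beta\ge0$ with $\sum_i\beta_i=n$ and $\beta\cdot D=h(\beta)$. A normal can be found by linear programming. If it is strictly positive and $D(z)\le D$, then
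$$h(\beta)\le\beta\cdot D(z)\le\beta\cdot D=h(\beta),$$
so $D(z)=D$ and $\beta$ supports $z$.

Call item $j$ a *bad*, a *good* or *neutral* according as $\min_id_{ij}$ is positive, negative or zero. For a vector $v$, let $\operatorname{osc}v=\max_iv_i-\min_iv_i$.

## 4. Proof of Theorem 2(1)

Rescale each agent's utility so that $D^0=\mathbf 1$. This does not affect fairness or stability. Fix a normal $\beta^0$ at $\mathbf 1$ and an allocation $z^0$ with $D(z^0)\le\mathbf 1$.

### 4.1 The frontier is nearly flat

**Lemma 4.** We have $\operatorname{osc}\beta^0\le2ns'$. If $D\in\mathcal F$ and $\|D-\mathbf 1\|_\infty\le\rho$, every normal $\beta$ at $D$ satisfies
$$\tfrac12\le\beta_i\le2,\qquad \beta_k\le(1+\kappa)\beta_i,\qquad |\beta_iD_i-1|\le\kappa\qquad\text{for all }i,k.\tag{1}$$

*Proof.* Let $\sigma\in\{s,s'\}$ and $i\ne k$. Stability gives $(1+\sigma^2)\mathbf 1^{ik\sigma}\in\mathcal U$. This vector is coordinatewise at most
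$$(1+2\sigma^2)\mathbf 1+\sigma(\mathbf 1_i-\mathbf 1_k),$$
which therefore also lies in $\mathcal U$. Take its inner product with $\beta$, choosing $\beta_i$ minimal and $\beta_k$ maximal. This gives
$$\sigma\operatorname{osc}\beta\le2n\sigma^2+\beta\cdot(\mathbf 1-D).\tag{2}$$
With $D=\mathbf 1$ and $\sigma=s'$, this is the first claim.

For general $D$ we have $\beta^0\cdot(D-\mathbf 1)\ge0$. Both normals have mean $1$, so
$$\beta\cdot(\mathbf 1-D)\le(\beta-\beta^0)\cdot(\mathbf 1-D)\le n\rho\,(\operatorname{osc}\beta+\operatorname{osc}\beta^0).$$
Since $n\rho=s/2$, inequality (2) with $\sigma=s$ yields $\operatorname{osc}\beta\le4ns+2ns'\le5ns$. Now (1) follows from $|\beta_i-1|\le\operatorname{osc}\beta$, $\kappa=6ns$ and $ns\le1/30$. ∎

In particular, $D(z^0)=\mathbf 1$ and $\beta^0$ supports $z^0$.

### 4.2 Nearby profiles have nearby allocations

Put $w_j=|\min_id_{ij}|$, and use the seminorm
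$$\|z-z^0\|=\sum_{i,j}w_j|z_{ij}-z^0_{ij}|.$$

**Lemma 5.** Let $D\in\mathcal F$ satisfy $\|D-\mathbf 1\|_\infty\le\rho$. If $z$ minimizes $\|z-z^0\|$ among allocations with $D(z)=D$, then $\|z-z^0\|<\kappa$.

*Proof.* Let $\beta$ be a normal at $D$. By Lemma 4 and Section 3, allocations with profile $D$ exist, and $\beta$ supports them.

Suppose agent $i$ holds some of item $j$ in $z$ or in $z^0$. By (1), $d_{ij}$ has the sign of $\min_ld_{lj}$, and
$$(1-\kappa)w_j\le|d_{ij}|\le(1+\kappa)w_j.\tag{3}$$
In particular, neutral items contribute nothing to either profile.

For each non-neutral item, decompose the change from $z^0$ to $z$ into transfers from agents whose share decreases to agents whose share increases. Each transfer lowers the disutility of one agent $k$ and raises that of another agent $i$: either a bad passes from $k$ to $i$, or a good passes from $i$ to $k$. Represent it by an arc $k\to i$. Its *weight* is $w_j$ times the amount transferred, and its *rate* is $r=d_{ij}/d_{kj}>0$.

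For both kinds of transfer, the support conditions for $z^0$ and $z$ give
$$\beta^0_k/\beta^0_i\le r\le\beta_k/\beta_i.$$
So the product of the rates around any directed cycle is $1$.

Suppose there were a simple directed cycle, with rates $r_1,r_2,\dots$. Shrink its transfers so that the relief to their tails falls by $\epsilon,\ r_1\epsilon,\ r_1r_2\epsilon,\dots$, for small $\epsilon>0$. Every disutility is unchanged and $\|z-z^0\|$ decreases, a contradiction. Hence the digraph is acyclic.

Its total weight is $W=\frac12\|z-z^0\|$. Let $I_i$ and $O_i$ be the weights entering and leaving $i$. By (3),
$$|I_i-O_i|\le\rho+\kappa(I_i+O_i).$$
An acyclic flow decomposes into paths with fewer than $n$ arcs each and total value $\frac12\sum_i|I_i-O_i|$. Therefore $W\le n(n\rho/2+\kappa W)$. Since $n\kappa\le\frac12$, we get $2W\le2n^2\rho=ns<\kappa$. ∎

### 4.3 Threshold exchange rates

For an ordered pair $k\ne i$, the *$(k,i)$-options* in an allocation $z$ are:

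- each bad $j$, which $k$ could hand to $i$, with *stock* $w_jz_{kj}$;
- each good $j$ with $d_{ij}<0$ and $d_{kj}<0$, which $i$ could hand to $k$, with *stock* $w_jz_{ij}$.

The *rate* of an option is $d_{ij}/d_{kj}>0$.

Let $\theta_{ki}$ be the least $r$ such that the $(k,i)$-options of rate at most $r$ have total stock at least $\kappa$ in $z^0$. If there is no such $r$, or if it exceeds $1+\kappa$, set $\theta_{ki}=1+\kappa$.

**Lemma 6.** Suppose $\|z-z^0\|<\kappa$ and $z$ is supported by some $\beta$ with $\max\beta\le(1+\kappa)\min\beta$. Then, for all $k\ne i$:

(a) the $(k,i)$-options of rate below $\theta_{ki}$ have total stock less than $2\kappa$ in $z$;

(b) $\beta_k\le\theta_{ki}\beta_i$.

*Proof.* The stock in (a) is less than $\kappa$ in $z^0$, and it changes by less than $\kappa$.

Part (b) is immediate if $\theta_{ki}=1+\kappa$. Otherwise the options of rate at most $\theta_{ki}$ have stock at least $\kappa$ in $z^0$. So one of them, of rate $r$ say, has positive stock in $z$. The support condition for that item gives $\beta_k\le r\beta_i\le\theta_{ki}\beta_i$. ∎

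### 4.4 The allocation

Define the linear forms $\Delta_{ki}(v)=\theta_{ki}v_k-v_i$ and the convex cone
$$P=\{v\in\mathbb R^n_{++}:\Delta_{ki}(v)\ge0\text{ for all }k\ne i\}.$$
By Lemma 6(b) applied to $z^0$, the vector $v^0$ with $v^0_i=(\max\beta^0)/\beta^0_i$ lies in $P$. Hence, if each arc $k\to i$ of the complete digraph is labelled $\theta_{ki}$, the product around every cycle is at least $1$.

For $l=1,\dots,n$, let $v^l_i$ be the least product along a path from $l$ to $i$, with $v^l_l=1$. Then $v^l\in P$. Moreover, every $v\in P$ satisfies $v_k/v_l\le v^l_k$. Consequently
$$\Delta_{ki}(v^i)\ge\theta_{ki}\frac{v_k}{v_i}-1\qquad\text{for all }v\in P.\tag{4}$$

Now set
$$x=v^0+\lambda\sum_{l=1}^nv^l,\qquad D=t(x)\,x.$$

We check that $D$ is close to $\mathbf 1$. We have $\min v^0=1$, and Lemma 4 gives $\operatorname{osc}v^0\le3ns'$. Every $v\in P$ satisfies $\max v\le(1+\kappa)\min v$, so $\operatorname{osc}v^l\le\kappa$ for $l\ge1$. It follows that
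$$1\le x_i\le2,\qquad \operatorname{osc}x\le3ns'+\lambda n\kappa=\rho.$$
Since $t(\mathbf 1)=1$, we have $1/\max x\le t(x)\le1/\min x$. Therefore $\frac12\le t(x)\le1$ and $\min D\le1\le\max D$. This gives $\|D-\mathbf 1\|_\infty\le\rho$.

**Let $z$ be the allocation of Lemma 5 for this $D$.** The construction uses sorting, shortest paths and a constant number of linear programs, so it takes polynomial time.

Let $\beta$ be a normal at $D$, with payments $p$ and earnings $E_i=\beta_iD_i$. By (1), $|E_i-1|\le\kappa$, which proves the claim about budgets. It remains to prove that $z$ is $Q$-fair.

Put $g_{ki}=\theta_{ki}\beta_i/\beta_k$. By Lemmas 4–6, $1\le g_{ki}\le(1+\kappa)^2$.

**Lemma 7.** For all $k\ne i$,
$$E_i-E_k\le\Big(1-\frac\lambda8\Big)\Big(1-\frac1{g_{ki}}\Big).$$

*Proof.* Write $g=g_{ki}$. By Lemma 6(b), the vector $(1/\beta_l)_l$ lies in $P$. Applying (4) to it gives
$$\Delta_{ki}(D)\ge t(x)\,\lambda\,\Delta_{ki}(v^i)\ge\tfrac\lambda2(g-1).$$
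Multiplying by $\beta_i\ge\frac12$, we get $gE_k-E_i\ge\frac\lambda4(g-1)$. Equivalently,
$$E_i-E_k\le(1-1/g)\;g\,(E_k-\lambda/4).$$
Finally, $g(E_k-\lambda/4)\le(1+\kappa)^3-\lambda/4\le1-\lambda/8$, because $\kappa\le\lambda/32$. ∎

### 4.5 There is no objection

Suppose $(a,b,y)$ is a $Q$-objection to $z$. Put $X_i=a_iy_i$, with $X_i=0$ when $a_i=0$. Define
$$\ell_{ij}=\beta_id_{ij}-p_j\ge0,\qquad \delta_i=a_iE_i-p\cdot X_i.$$
The objection says that $\delta_i\ge\ell_i\cdot X_i$ for every $i$, with one strict inequality. In particular $\delta_i\ge0$. Summing over $i$,
$$L:=\sum_i\ell_i\cdot X_i\;<\;\Gamma:=\sum_i\delta_i=\sum_i(a_i-b_i)E_i\;\le\;2Q\kappa.\tag{5}$$
The last step uses $\sum a_i=\sum b_i\le Q$ and $|E_i-1|\le\kappa$. We will reach a contradiction by showing $L\ge\Gamma$.

**Step 1: the objection as a flow.** Since $\sum_iX_i=\sum_kb_kz_k$, there are numbers $\xi_{kij}\ge0$ with
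$$\sum_i\xi_{kij}=b_kz_{kj},\qquad \sum_k\xi_{kij}=X_{ij}.$$
For $k\ne i$ define
$$F_{ki}=\sum_{j\text{ bad}}p_j\,\xi_{kij}+\sum_{j\text{ good}}|p_j|\,\xi_{ikj},\qquad
L_{ki}=\sum_{j\text{ bad}}\ell_{ij}\,\xi_{kij}+\sum_{j\text{ good}}\ell_{kj}\,\xi_{ikj}.$$
Then $L\ge\sum_{k\ne i}L_{ki}$. The net inflow of $F$ at $i$ is
$$\sum_{k\ne i}(F_{ki}-F_{ik})=p\cdot X_i-b_iE_i=(a_i-b_i)E_i-\delta_i.$$
For a set $A$ of agents, let $q(A)=\sum_{i\in A}(a_i-b_i)$, which is an integer. Summing the net inflows over $A$ and using (5) gives
$$\sum_{k\notin A,\ i\in A}F_{ki}\ge q(A)-4Q\kappa.\tag{6}$$

**Step 2: almost all of the flow is costly.** Fix $k\ne i$. We have $|p_j|\le2w_j$, $\xi_{kij}\le Qz_{kj}$ and $\xi_{ikj}\le Qz_{ij}$. So by Lemma 6(a), the options of rate below $\theta_{ki}$ contribute at most $4Q\kappa$ to $F_{ki}$.

Every other item that contributes to $F_{ki}$ is of one of three kinds.

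- It is a bad held by $k$, of rate $r\ge\theta_{ki}$. Then $\ell_{ij}/p_j=r\beta_i/\beta_k-1\ge g_{ki}-1$.
- It is a good held by $i$ with $d_{kj}<0$, of rate $r\ge\theta_{ki}$. Then $\ell_{kj}/|p_j|=1-\beta_k/(r\beta_i)\ge1-1/g_{ki}$.
- It is a good held by $i$ with $d_{kj}\ge0$. Then $\ell_{kj}/|p_j|\ge1$.

All three ratios are at least $1-1/g_{ki}$. Hence $L_{ki}\ge(1-1/g_{ki})(F_{ki}-4Q\kappa)^+$.

**Step 3: summing over cuts.** Let $A_\tau=\{i:E_i>\tau\}$. By Step 2 and Lemma 7,
$$\begin{aligned}
\Big(1-\frac\lambda8\Big)L&\ge\sum_{k\ne i}(E_i-E_k)^+(F_{ki}-4Q\kappa)^+\\
&=\int_{\mathbb R}\ \sum_{k\notin A_\tau,\ i\in A_\tau}(F_{ki}-4Q\kappa)^+\,d\tau .
\end{aligned}$$

We claim that the integrand is at least $(1-\lambda/8)\,q(A_\tau)$. This is trivial if $q(A_\tau)\le0$. Otherwise $q(A_\tau)\ge1$ by integrality. The sum has at most $n^2/4$ terms, so by (6) it is at least
$$q(A_\tau)-(4+n^2)Q\kappa\;\ge\; q(A_\tau)-\frac\lambda8\;\ge\;\Big(1-\frac\lambda8\Big)q(A_\tau).$$

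Since $\sum_i(a_i-b_i)=0$, we have $\int_{\mathbb R}q(A_\tau)\,d\tau=\sum_i(a_i-b_i)E_i=\Gamma$. Thus $L\ge\Gamma$, contradicting (5). This proves Theorem 2(1). ∎

## 5. Proof of Theorem 1

The type of the problem is decided by linear programming.

**Negative problems.** By Theorem 2(1), it suffices to find a point that is both $s$-stable and $s'$-stable. Use the following local search.

> Start with $x=\mathbf 1$. While there are $i\ne k$ and $\sigma\in\{s,s'\}$ with $t(x^{ik\sigma})>(1+\sigma^2)\,t(x)$, replace $x$ by $x^{ik\sigma}$. On termination, output $D^0=t(x)x$.

By homogeneity of $t$, the output is stable at both scales.

Throughout the search $\prod_ix_i=1$, so $\sum_ix_i\ge n$. Let $H=\max_i\sum_j|d_{ij}|$. Giving agent $i$ the fraction $x_i/\sum_lx_l$ of every item shows that $t(x)\le H/n$.

Each move multiplies $t(x)$ by more than $1+s'^2$, and $1/s'=O(n^8Q)$. The number of moves is therefore
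$$O\big(n^{16}Q^2\log(H/t(\mathbf 1))\big).$$
The number $t(\mathbf 1)$ is the positive optimum of a linear program in the input data, so the logarithm is polynomial in the input length. Each move adds $O(\log(nQ))$ bits to $x$ and requires $O(n^2)$ linear programs. This proves part 2.

**Null problems.** By [1], any allocation with zero utilities is competitive. A linear program finds one.

**Positive problems.** By [1], an allocation is competitive exactly when it has the profile $U$ that maximizes $\sum_{i\in N_+}\log U_i$ subject to zero utility outside $N_+$. Step 2 of the proof in [1] gives the following facts about the equilibrium prices $\pi$. Items of nonzero price are held only by $N_+$. Each $i\in N_+$ spends exactly $1$, and $u_{ij}=\pi_jU_i$ whenever $z_{ij}>0$.

Consider the bipartite graph of holdings between $N_+$ and the items of nonzero price. In each component, these equations determine all $\pi_j$ and $1/U_i$ up to a common factor, as products of input numbers and their inverses. The factor is fixed because the component's prices sum to its number of agents. Hence $U$ is rational, of polynomial bit length.

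On a region $2^{-\mathrm{poly}}\le U_i\le H$ containing the optimum, the objective is strongly concave with modulus $H^{-2}$. The ellipsoid method followed by continued-fraction rounding [16] therefore finds $U$ exactly in polynomial time. A linear program then finds $z$.

Finally, in a competitive division each $z_k$ costs at most the common budget, and each strictly preferred bundle costs more. Pricing both sides of $\sum a_iy_i=\sum b_kz_k$ rules out objections in which all members gain strictly. ∎

## 6. Proof of Theorem 2(2)

Write $D=D(z)$ and $\gamma_i=1/D_i$. The allocation is efficient. So goods are held only by agents who like them, and neutral items only by agents indifferent to them.

For $k\ne i$, let $R_{ki}$ be the total relief that $k$ would obtain from all $(k,i)$-options of rate below $D_i/D_k$. A bad contributes $d_{kj}z_{kj}$, and a good contributes $|d_{kj}|z_{ij}$.

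Suppose $R_{ki}\ge D_k/Q$. Exercising a suitable fraction of these options gives bundles $z'_k,z'_i$ with $z'_k+z'_i=z_k+z_i$ and
$$d_k\cdot z'_k=(1-1/Q)D_k,\qquad d_i\cdot z'_i<(1+1/Q)D_i.$$
Take $b_k=b_i=Q$, $a_k=Q-1$, $a_i=Q+1$, $y_k=Qz'_k/(Q-1)$ and $y_i=Qz'_i/(Q+1)$. This is a $2Q$-objection, a contradiction. Hence $\gamma_kR_{ki}<1/Q$ for all $k\ne i$.

Now
$$n-h(\gamma)=\sum_{l,j}z_{lj}\Big(\gamma_ld_{lj}-\min_{l'}\gamma_{l'}d_{l'j}\Big).$$
A positive term comes from a bad held by some $k$ with minimizer $i$, or from a good held by some $i$ with minimizer $k$. In both cases the item is a $(k,i)$-option of rate below $D_i/D_k$, and the term is at most $\gamma_k$ times its contribution to $R_{ki}$. Therefore
$$n-h(\gamma)\le\sum_{k\ne i}\gamma_kR_{ki}\le n^2/Q.$$
Since $\gamma\cdot D(z')\ge h(\gamma)$ for every allocation $z'$, the claim follows. ∎

## 7. Proof of Theorem 3

**Unary entitlements.** Replace agent $i$ by $B_i$ identical clones, and let $N=\sum_iB_i$. Compute an $N^2$-fair allocation for the clones by Theorem 1, and give each agent the sum of her clones' bundles.

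Clones of one agent have equal disutility, by envy-freeness. A weighted objection $(S,T)$ would thus give an $N^2$-objection for the clones. Indeed, put $a=B(T)$ on the clones of $S$ and $b=B(S)$ on the clones of $T$, and split each objecting agent's new bundle equally among her clones.

**Binary entitlements.** We use the following result of Kroer, Mehta and Nan [11, Theorem 1], proved independently in [12]: *computing an exact competitive equilibrium for linear chores with positive rational disutilities $d_{ij}$ and earning requirements $B_i$ is CLS-complete.*

Scale such an instance so that its data are integers, and let $H=\max_i\sum_jd_{ij}$. Let $M>m$ be an integer to be fixed below. Replace agent $i$ by a small clone with entitlement $1$ and a large clone with entitlement $MB_i-1$.

Take an allocation that is weighted group fair for groups of size at most two. Let $z_i$ be the sum of the bundles of $i$'s two clones, and put $D_i=d_i\cdot z_i$ and $\mu_i=D_i/(MB_i)$. The conditions for singletons imply that the small clone has disutility $\mu_i$ and the large clone has disutility $D_i-\mu_i$. They also imply $D_i>0$, since an empty bundle would be envied.

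Define
$$\mathcal E=\{(k,j):d_{kj}/\mu_k\le d_{ij}/\mu_i\text{ for all }i\}.$$
We claim that
$$(k,j)\notin\mathcal E\quad\Longrightarrow\quad z_{kj}<\mu_k/d_{kj}\le H/M.\tag{7}$$

Suppose instead that $z_{kj}\ge\mu_k/d_{kj}$, and choose $i$ with $d_{ij}/\mu_i<d_{kj}/\mu_k$. Let $T$ consist of the two clones of $k$. Let $S$ consist of the large clone of $k$ and the small clone of $i$. The two groups have equal entitlement.

Out of $z_k$, give the small clone of $i$ the amount $\mu_k/d_{kj}$ of item $j$, and give the large clone of $k$ the rest. The first gains strictly and the second is indifferent. This contradiction proves (7).

Every agent $k$ occurs in some pair of $\mathcal E$. Otherwise (7) would give $D_k<m\mu_k<D_k$.

Consider the linear program that minimizes $\eta\ge0$ over allocations $z'$ subject to
$$z'_{kj}\le\eta\quad\text{for }(k,j)\notin\mathcal E,$$
$$B_kd_{kj}D_i(z')\le B_id_{ij}D_k(z')\quad\text{for }(k,j)\in\mathcal E\text{ and all }i.$$
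By (7), the point $(z,H/M)$ is feasible. For every possible $\mathcal E$, the coefficients are independent of $M$. So the optimum is either $0$ or at least $2^{-K}$, where $K$ is a fixed polynomial in the original input length. Choose $M>\max(m,2^KH)$, of polynomial bit length. The optimum is then $0$.

Let $z'$ be an optimal solution. Some $D_i(z')$ is positive, and every agent occurs in $\mathcal E$, so the constraints force all $D_k(z')$ to be positive. The weights $\beta_i=B_i/D_i(z')$ then support $z'$, and agent $i$ earns exactly $B_i$. We have recovered an exact equilibrium of the original instance in polynomial time. ∎
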